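\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\nub}{nub}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}
\title{Uniform admissibility for groups with a Cartan decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a totally disconnected locally compact group with an undistorted Cartan decomposition, of any rank, is uniformly admissible and hence of type I. We deduce that a group acting properly and cocompactly on a thick, locally finite building without spherical factors is uniformly admissible exactly when the building is Euclidean and the action is strongly transitive. The first result was known for reductive $p$-adic groups by Bernstein and for groups of tree automorphisms by Houdayer and Morando.
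\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{MSC2020: 22D10, 22D12, 22E50, 20E42}
\footnotetext{Keywords: Uniform admissibility, type I groups, Cartan decomposition, tidy subgroups, buildings}}

\section{Introduction}

Harmonic analysis on a reductive $p$-adic group rests on Bernstein's uniform admissibility theorem (\cite{Ber74}): the dimension of the space of vectors fixed by a given compact open subgroup is bounded over all irreducible representations. In particular the group is of type I. One would like to know which groups with the same geometry, but with no algebraic structure, share this property. In rank one this is the subject of Nebbia's conjecture on groups acting on trees (\cite{Neb99}, see also \cite{HR19}), which was recently proved by Houdayer and Morando (\cite{HM26}). This paper settles the corresponding problem in every rank by showing that the Cartan decomposition alone is enough.

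More precisely, let $G$ be a totally disconnected locally compact group with $G=CZC$, where $C$ is compact and $Z$ is an undistorted subgroup that is an extension of $\bZ^r$ by a compact group. We prove that $G$ is uniformly admissible, with complex coefficients and also in non-defining characteristics (Theorem \ref{Thm-main}). Hence every such group acting properly and strongly transitively on a locally finite Euclidean building is of type I, because the geometry supplies the decomposition (Corollary \ref{Cor-geom}). We also prove a converse, which determines all uniformly admissible groups acting properly and cocompactly on thick, locally finite buildings without spherical factors (Theorem \ref{Thm-building}).

Theorem \ref{Thm-main} was known for reductive groups (\cite{Ber74}, and \cite{Vig96} for modular coefficients), for quasi-reductive groups (\cite{Sol18}), and for groups of tree automorphisms that are two-transitive on the boundary (\cite{HM26}, after the special cases in \cite{Ols77,Ama03,Cio15,Sem22}). For these groups and complex coefficients we claim nothing new. For faithful actions on thick Euclidean buildings one could try to reduce to these cases by classification (see \cite{CM15}). Our proof uses no classification and no building. The converse in Theorem \ref{Thm-building} is an analogue of the results on Gelfand pairs in \cite{Lec10,APVM13,CC15}, with commutativity of the Hecke algebra weakened to a polynomial identity. For non-amenable groups acting minimally on trees, type I already implies two-transitivity on the boundary (\cite{CKM23}). We do not prove this stronger form of the converse in higher rank.

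Our use of decomposed subgroups parallels the method of Fintzen's paper \cite{Fin22}. She deforms a compact open subgroup along a cocharacter until it has an Iwahori decomposition, passes to a space of fixed vectors to obtain a decomposed pair in the sense of \cite{BK98,Blo05}, and recovers the original representation from this pair. We carry out analogous steps along all directions of $Z$, with Willis's tidy subgroups in place of Moy--Prasad subgroups. The fixed vectors are taken for a compact group $N$ that lies in every subgroup that is tidy for $Z$, and the remaining vectors only see subgroups of $Z$ of smaller rank. The last step of the proof is Bernstein's dimension count. That count needs admissibility as an input, and it needs small subgroups that are both decomposed and normal in a fixed compact open subgroup. We prove the former by comparing Hilbert multiplicities, a technique borrowed from the theory of holonomic modules (\cite{Ber72}). We avoid the latter by a comparison of different levels (Lemma \ref{Lemma-key}).

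\section{The main theorems and their corollaries}

Let $G$ be a totally disconnected locally compact group and $R$ an algebraically closed field. We call a compact open subgroup of $G$ \emph{good} if its pro-order is invertible in $R$, and we assume that good subgroups exist. This is no restriction in characteristic zero.

We write $\cH$ for the convolution algebra of locally constant, compactly supported $R$-valued measures on $G$. If $K$ is a compact subgroup of invertible pro-order, then $e_K$ denotes its normalized Haar measure. We identify elements of $G$ with Dirac measures. The group $G$ is \emph{uniformly admissible over $R$} if for every compact open subgroup $K$ there is an integer $\beta(K)$ such that $\dim V^K\leq \beta(K)$ for all irreducible smooth $R$-representations $V$ of $G$.

A \emph{Cartan decomposition} of $G$ consists of a compact subset $C$ and a closed subgroup $Z$ with the following properties.
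\begin{itemize}
\item[(C1)] $G=CZC$.
\item[(C2)] $Z$ has a compact, relatively open, normal subgroup $Z_0$ with $Z/Z_0\simeq\bZ^r$. We write $|z|$ for the $\ell^1$-norm of the image of $z\in Z$ in $\bZ^r$.
\item[(C3)] $Z$ is undistorted: for every compact $\Omega\subset G$ there is a constant $c$ such that $|z|\leq cn$ for all $n\geq 1$ and $z\in Z\cap\Omega^n$.
\end{itemize}
We will see in Section \ref{Sec-main} that (C3) is automatic if no element of $Z\setminus Z_0$ normalizes a compact open subgroup of $G$.

\begin{Thm}\label{Thm-main}
If $G$ has a Cartan decomposition, then $G$ is uniformly admissible over $R$.
\end{Thm}

The passage to unitary representations is classical (see \cite{Ber74}). We recall the argument because we need it again in Section \ref{Sec-building}.

\begin{Cor}\label{Cor-typeI}
Suppose that $G$ has a Cartan decomposition, let $R=\bC$, and let $K$ be a compact open subgroup. Then $e_K\cH e_K$ embeds into a product of matrix algebras of size at most $\beta(K)$, and $\dim\pi^K\leq\beta(K)$ for every irreducible unitary representation $\pi$. In particular, $G$ is CCR and of type I.
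\end{Cor}

\begin{proof}
We only use that $G$ is $\sigma$-compact and uniformly admissible. The algebra $A=e_K\cH e_K$ has countable dimension, so its Jacobson radical is nil. If $h$ lies in the radical, then $h^*h$ acts on $L^2(G)$ by a nilpotent self-adjoint operator, so $h=0$. The simple $A$-modules are the non-zero spaces $V^K$ with $V$ irreducible and smooth. This gives the embedding.

By the Amitsur--Levitzki theorem, $A$ satisfies the standard identity of degree $2\beta(K)$. This identity is multilinear, so it passes to the strong closure of $\pi(A)$, which is the algebra of all bounded operators on $\pi^K$. Hence $\dim\pi^K\leq\beta(K)$. Thus every element of $\cH$ acts on $\pi$ with finite rank, and $G$ is CCR.
\end{proof}

\begin{Cor}\label{Cor-geom}
Let $G$ act continuously and isometrically on a metric space $\sB$, such that $\{g\in G\mid d(o,go)\leq t\}$ is compact for all $o\in\sB$ and $t\geq0$. Suppose that $\sB$ contains a subspace $\sA$ isometric to $\bR^r$ whose stabilizer acts cocompactly on it, and that any two points of $\sB$ lie in a common $G$-translate of $\sA$. Then $G$ is uniformly admissible over $R$, CCR and of type I.

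In particular, this holds if $G$ acts continuously, properly and strongly transitively on a locally finite Euclidean building.
\end{Cor}

\begin{proof}
The stabilizer $H$ of $\sA$ is closed. The kernel $Z_0$ of $H\to\mathrm{Isom}(\sA)$ is compact, and it is open in $H$ because a Lie group has no small subgroups. Thus $H/Z_0$ is a crystallographic group. By Bieberbach's theorem its translations form a lattice. Let $Z\subset H$ be the preimage of this lattice, so that (C2) holds.

Fix $o\in\sA$. Since $|z|$ is comparable to $d(o,zo)$, the triangle inequality gives (C3). Choose $t$ such that every point of $\sA$ is within distance $t$ of $Zo$, and put $C=\{g\mid d(o,go)\leq t\}$. Given $g\in G$, choose $h\in G$ with $ho,hgo\in\sA$, and then $z_1,z_2\in Z$ with $h^{-1}z_1\in C$ and $z_2^{-1}hg\in C$. Then $g=(h^{-1}z_1)(z_1^{-1}z_2)(z_2^{-1}hg)\in CZC$. Now apply Theorem \ref{Thm-main} and Corollary \ref{Cor-typeI}.
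\end{proof}

The building in Corollary \ref{Cor-geom} need not be thick or irreducible, and the action may have any profinite kernel. For thick buildings the hypothesis is also necessary.

\begin{Thm}\label{Thm-building}
Let $\sB$ be a thick, locally finite building of finite rank whose Weyl group has no finite irreducible component. Let $G$ act on $\sB$ by type-preserving automorphisms, with compact open chamber stabilizers and finitely many orbits of chambers. Then $G$ is uniformly admissible over $\bC$ if and only if $\sB$ is Euclidean and $G$ acts strongly transitively on it.
\end{Thm}

\section{Proof of Theorem \ref{Thm-main}}\label{Sec-main}

Fix a Cartan decomposition of $G$. If $r=0$, then $G$ is compact and the theorem is clear, so we assume $r\geq1$. We first describe $\cH$ in terms of commutative subalgebras, and only afterwards turn to representations.

For $g\in G$, let $s(g)$ be the minimum of $|JgJ/J|$ over all compact open subgroups $J$. This is Willis's scale of $g^{-1}$. We call $J$ \emph{tidy} for $g$ if it attains the minimum. By \cite[Theorem 3.1]{Wil01} this agrees with the original definition, which includes an Iwahori-type decomposition of $J$. We use the following three results.
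\begin{itemize}
\item[(W1)] The intersection of two subgroups that are tidy for $g$ is tidy for $g$ (\cite[Lemma 10]{Wil94}).
\item[(W2)] Let $\nub(g)$ be the intersection of all subgroups that are tidy for $g$. It has no proper, relatively open subgroup normalized by $g$. If a compact open subgroup $K$ contains $\nub(g)$, then $\bigcap_{i=0}^n g^iKg^{-i}$ is tidy for $g$ for some $n$ (\cite[Section 4]{Wil15} and \cite[Lemma 1]{Wil94}).
\item[(W3)] Some compact open subgroup $J_*$ is tidy for all $z\in Z$. There are finitely many homomorphisms $\alpha_j:Z/Z_0\to\bZ$ and constants $c_j>0$ such that
$$\log s(z)=\sum_j c_j\max(\alpha_j(z),0)\qquad\text{for all } z\in Z.$$
\end{itemize}
The first part of (W3) is the theorem of Shalom and Willis that a group of automorphisms has a common tidy subgroup if it is finitely generated nilpotent modulo a normal subgroup that stabilizes a compact open subgroup (\cite[Section 4]{SW13}). The elements of $Z_0$ have scale one and hence normalize $J_*$, so $s$ factors through $Z/Z_0$. The formula is then that of \cite[Section 6]{Wil04}, applied to a finitely generated subgroup of $Z$ that surjects onto $Z/Z_0$.

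The function $g\mapsto\log|J_*gJ_*/J_*|+\log|J_*g^{-1}J_*/J_*|$ is subadditive and locally constant, and on $Z$ it equals $\sum_jc_j|\alpha_j|$. If no element of $Z\setminus Z_0$ normalizes a compact open subgroup, then this sum is a norm on $\bR^r$. This justifies the remark about (C3) made above.

For an open subgroup $Y$ of $Z$ we put $Y_0=Y\cap Z_0$, and we call the rank of $Y/Y_0$ the rank of $Y$. We write $N=N(Y)$ for the closed subgroup of $G$ generated by the groups $\nub(y)$ with $y\in Y$.

\begin{Lemma}\label{Lemma-nub}
\begin{enumerate}
\item[(a)] The group $N$ is compact and normalized by $Y$, and its pro-order is invertible in $R$.
\item[(b)] If $\rho$ is a non-trivial irreducible smooth representation of $N$, then the stabilizer $Y_\rho$ of its isomorphism class is an open subgroup of $Y$ of smaller rank.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $N\subset J_*$, and $Y$ permutes the groups $\nub(y)$. By (W2), an open subgroup of $N$ that is normalized by $Y$ contains every $\nub(y)$ and therefore equals $N$. Applying this to the largest open normal subgroup of $N$ of invertible pro-order gives (a).

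If the $Y$-orbit of $\rho$ were finite, the intersection of the kernels of its members would be a proper open subgroup of $N$ normalized by $Y$. So $Y_\rho$ has infinite index in $Y$. Choose an open normal subgroup $K$ of $J_*$ with $K\cap N\subset\ker\rho$. The commutator of an element of $Y\cap K$ with an element of $N$ lies in $K\cap N$, so $Y\cap K\subset Y_\rho$. Hence $Y_\rho$ is open and meets $Y_0$ in a subgroup of finite index. Its image in $Y/Y_0$ therefore has infinite index.
\end{proof}

Let $k$ be the rank of $Y$. We call $b_1,\dots,b_k\in Y$ an \emph{adapted basis} if their images form a basis of $Y/Y_0$ and no $\alpha_j$ takes both a positive and a negative value on them. We then write $Y^+$ for the monoid generated by $Y_0$ and the $b_i$. By (W3),
\begin{equation}\label{eq-scale}
s(yy')=s(y)s(y')\qquad\text{for } y,y'\in Y^+.
\end{equation}
Every rational fan has a refinement whose cones are spanned by parts of lattice bases. Hence $Y$ is the union of the monoids $Y^+$ attached to finitely many adapted bases.

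\begin{Lemma}\label{Lemma-decomposed}
Let $b_1,\dots,b_k$ be an adapted basis, and let $K$ be a good subgroup that contains $N$ and is normalized by $Y_0$. There are an open subgroup $J\subset K$ and an integer $m\geq1$ with the following properties. Put $a_i=b_i^m$ and $T_i=e_Ja_ie_J$, and for $\bn\in\bN^k$ put $a^{\bn}=a_1^{n_1}\cdots a_k^{n_k}$ and $T^{\bn}=e_JT_1^{n_1}\cdots T_k^{n_k}$.
\begin{enumerate}
\item[(a)] The $T_i$ commute, and $T^{\bn}=e_Ja^{\bn}e_J$.
\item[(b)] For every open normal subgroup $L$ of $J$ there is a finite set $F\subset\bN^k$ such that every $\bn\in\bN^k$ can be written as $\bn'+\bn''$ with $\bn'\in F$, $\bn''\in\bN^k$ and
$$e_La^{\bn}e_J=e_La^{\bn'}T^{\bn''}.$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that $J'$ is normalized by $Y_0$ and is tidy for $b\in Y$. For $y\in Y$ we have $y^{-1}by\in bY_0$, so $|J'y^{-1}byJ'/J'|=|J'bJ'/J'|=s(b)$. Hence $yJ'y^{-1}$ is tidy for $b$ as well.

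Put $J_0=K$, and use (W2) to choose successively finite intersections $J_i=\bigcap_{l}b_i^lJ_{i-1}b_i^{-l}$ that are tidy for $b_i$. This is possible because each $J_i$ contains $N$. Each $J_i$ is also normalized by $Y_0$. By the previous paragraph and (W1), the group $J=J_k$ is tidy for all of $b_1,\dots,b_k$. It is also tidy for the elements of $Y_0$.

If $J$ is tidy for $y,y'\in Y^+$, then \eqref{eq-scale} gives
$$s(yy')\leq|Jyy'J/J|\leq|JyJy'J/J|\leq s(y)s(y')=s(yy').$$
It follows that $J$ is tidy for all elements of $Y^+$ and that $JyJy'J=Jyy'J$. Therefore
\begin{equation}\label{eq-mult}
e_Jye_Jy'e_J=e_Jyy'e_J\qquad\text{for } y,y'\in Y^+.
\end{equation}

Next we show that $Y_1=J\cap Y_0$ is normal in $Y$. Let $b\in Y^+$ and $J'=JY_0$. Then $J'bJ'=JbJ'$, so
$$s(b)\leq|J'bJ'/J'|=[J:J\cap bJ'b^{-1}]\leq[J:J\cap bJb^{-1}]=s(b).$$
Hence $J\cap bJ'b^{-1}=J\cap bJb^{-1}$. Since $Y_0\subset bJ'b^{-1}$, we obtain $Y_1\subset bY_1b^{-1}$. These two groups have the same finite index in $Y_0$, so they are equal. As $Y^+$ generates $Y$, the group $Y_1$ is normal.

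The group $Y/Y_1$ is finitely generated and has finite commutator subgroup, so its center has finite index. Choose $m$ such that all $a_i=b_i^m$ are central modulo $Y_1$. Since $Y_1\subset J$, part (a) follows from \eqref{eq-mult}.

For (b), let $\nu(\bn)$ be the number of $L$-orbits on $Ja^{\bn}J/J$. It is at most $[J:L]$. All orbits have the same size because $L$ is normal in $J$, so $|La^{\bn}J/J|=s(a^{\bn})/\nu(\bn)$. Suppose that $\bn=\bn'+\bn''$ and $\nu(\bn)=\nu(\bn')$. Then
$$|La^{\bn'}Ja^{\bn''}J/J|\leq\frac{s(a^{\bn'})s(a^{\bn''})}{\nu(\bn')}=|La^{\bn}J/J|.$$
The set $La^{\bn'}Ja^{\bn''}J$ contains $La^{\bn}J$, so the two are equal. This gives $e_La^{\bn}e_J=e_La^{\bn'}T^{\bn''}$. By Dickson's lemma, each of the finitely many fibers of $\nu$ has finitely many minimal elements for the product order on $\bN^k$. We take $F$ to be the set of all these minimal elements.
\end{proof}

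Let $\sD$ be the set of subalgebras $D\subset\cH$ that have a unit $e_{J_D}$ with $J_D$ good and are equipped with at most $r$ commuting generators. We write $D_{\leq n}$ for the span of the monomials of degree at most $n$ in these generators. The group $G$ is compactly generated. We fix a compact open symmetric generating set $\Omega$ containing $1$, and write $\cH_n$ for the space of elements of $\cH$ supported on $\Omega^n$. A product of subspaces of $\cH$ means the span of the products of their elements.

The next lemma is the main step. Its point is that $\sD(K)$ does not depend on $L$.

\begin{Lemma}\label{Lemma-key}
For every good subgroup $K$ there is a finite set $\sD(K)\subset\sD$ with the following property. For every good subgroup $L$ there are a finite-dimensional subspace $X\subset\cH$ and an integer $c\geq 1$ such that
$$e_L\cH_ne_K\subset\sum_{D\in\sD(K)}XD_{\leq cn}X\qquad\text{for all } n\geq1.$$
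\end{Lemma}

\begin{proof}
We prove the following claim by induction on the rank of the open subgroup $Y$ of $Z$.

\smallskip
\emph{For every $f\in\cH$ there is a finite set $\sD(Y,f)\subset\sD$ such that for every $f'\in\cH$ there are a finite-dimensional $X\subset\cH$ and an integer $c$ with}
$$f'zf\in\sum_{D\in\sD(Y,f)}XD_{\leq c(|z|+1)}X\qquad\text{for all } z\in Y.$$

By Lemma \ref{Lemma-nub}(a), $f$ is a finite sum $\sum_\rho e_\rho f$, where $e_\rho$ is the central idempotent of an irreducible smooth representation $\rho$ of $N=N(Y)$. It suffices to treat each summand.

Let $\rho$ be non-trivial. By Lemma \ref{Lemma-nub}(b) this cannot happen if $Y$ has rank zero. We have $f'ze_\rho f=f'e_{z\cdot\rho}zf$, and $f'e_{\rho'}\neq0$ for only finitely many $\rho'$. Thus $f'ze_\rho f$ vanishes unless $z$ lies in one of finitely many cosets $z_iY_\rho$. We apply the induction hypothesis to $Y_\rho$ and $e_\rho f$, with $f'z_i$ in place of $f'$. The set $\sD(Y_\rho,e_\rho f)$ does not depend on $f'$, so the claim holds for this summand.

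It remains to treat the case $f=e_Nf$. Choose a good subgroup $K'$ with $e_{K'}f=f$ that is normalized by the compact group $Y_0N$. Then $K'N$ is good, contains $N$, is normalized by $Y_0$, and fixes $f$ on the left. It suffices to consider the elements $z$ of the monoid $Y^+$ of one adapted basis. We apply Lemma \ref{Lemma-decomposed} to $K'N$, and let $D$ be generated by $e_J$ and the $T_i$. This algebra does not depend on $f'$.

Every $z\in Y^+$ has the form $ya^{\bn}$, where $y$ lies in a fixed compact subset of $Y$ and $\sum_i n_i$ is at most a constant times $|z|$. The element $f'y$ takes only finitely many values. Choose an open normal subgroup $L$ of $J$ that fixes all of them on the right. By Lemma \ref{Lemma-decomposed}(b),
$$f'zf=f'y\,e_La^{\bn}e_J\,f=(f'ya^{\bn'})\,T^{\bn''}f,$$
and $f'ya^{\bn'}$ runs through a finite subset of $\cH$. This proves the claim.

To deduce the lemma, note that $e_L\cH_ne_K$ lies in the span of the elements $e_Lge_K$ with $g\in\Omega^n$. Write $g=g_1zg_2$ with $g_1,g_2\in C$ and $z\in Z$. Then $z\in(\Omega\cup C^{-1})^{n+2}$, so $|z|$ is at most a constant times $n$ by (C3). The elements $f'=e_Lg_1$ and $f=g_2e_K$ take finitely many values. Hence we may take $\sD(K)=\bigcup_{g_2\in C}\sD(Z,g_2e_K)$.
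\end{proof}

We recall some standard facts on Hilbert polynomials (see \cite[Chapter 7]{KL00}). Let $D\in\sD$ and $d\geq0$. Let $M$ be a $D$-module of Krull dimension at most $d$ that is generated by a finite-dimensional subspace $M_0$. Then
$$\mu(M)=\lim_{n\to\infty}n^{-d}\dim_R D_{\leq n}M_0$$
exists, lies in $\frac1{d!}\bN$, and is independent of $M_0$. The function $\mu$ is additive in short exact sequences, and $\mu(M)>0$ if and only if $M$ is non-zero of Krull dimension $d$.

\begin{Lemma}\label{Lemma-admissible}
Every irreducible smooth $R$-representation $V$ of $G$ is admissible.
\end{Lemma}

\begin{proof}
Let $K$ be a good subgroup with $V^K\neq0$. We have to show that $V^K$ is finite dimensional. Let $L$ be the intersection of $K$ and the groups $J_D$ for $D\in\sD(K)$. Take $X$ and $c$ from Lemma \ref{Lemma-key}, and let $x_1,\dots,x_t$ be a basis of $X$. Choose $c'\geq1$ such that $\cH_{c'}$ contains the generators of all $D\in\sD(K)$.

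Suppose first that $R$ is uncountable. Since $V$ has countable dimension, $\End_G(V)=R$. As $e_K\in\sum_D XDX$ acts non-trivially on $V$, some $V^{J_D}$ is non-zero. Let $d\leq r$ be the largest Krull dimension of a finitely generated $D$-submodule of $V^{J_D}$, for $D\in\sD(K)$. We use the function $\mu$ attached to this $d$. It is defined on all finitely generated $D$-submodules of $(V^{J_D})^{\oplus m}$, for every $m$.

Let $v_1,\dots,v_m\in V^K$ be linearly independent. By the Jacobson density theorem, $v=(v_1,\dots,v_m)$ generates $V^{\oplus m}$. Let $D\in\sD(K)$, and let $M\subset V^{J_D}$ be a $D$-submodule generated by a finite-dimensional subspace $M_0$. Then $M_0^{\oplus m}\subset\cH_{n_0}v$ for some $n_0$. Hence
$$(D_{\leq n}M_0)^{\oplus m}\subset e_L\cH_{c'n+n_0}e_Kv\subset\sum_{D'\in\sD(K)}\sum_{i,j}x_iD'_{\leq c(c'n+n_0)}x_jv.$$
Taking dimensions, dividing by $n^d$ and letting $n$ tend to infinity, we obtain
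\begin{equation}\label{eq-multiplicity}
m\,\mu(M)\leq t\,(cc')^d\sum_{D'\in\sD(K)}\sum_{j=1}^t\mu(D'x_jv).
\end{equation}

We use this inequality twice. For $m=1$ it shows that $\mu(M)$ is bounded independently of $M$. So for each $D\in\sD(K)$ we can choose a finitely generated submodule $M_D\subset V^{J_D}$ with $\mu(M_D)$ maximal. Let $I_D\subset D$ be its annihilator. The module $D/I_D$ embeds into a finite power of $M_D$, so it has Krull dimension at most $d$. We claim that
\begin{equation}\label{eq-cyclic}
\mu(Dw)\leq\mu(D/I_D)\qquad\text{for all } m\geq1 \text{ and } w\in(V^{J_D})^{\oplus m}.
\end{equation}
Indeed, let $M'$ be generated by $M_D$ and the coordinates of $w$. By maximality $\mu(M'/M_D)=0$. The ideal $I_D$ is finitely generated, so $I_DM'$ is a quotient of a finite power of $M'/M_D$, and $\mu(I_DM')=0$. Since $I_Dw\subset(I_DM')^{\oplus m}$, we get $\mu(I_Dw)=0$. Finally $Dw/I_Dw$ is a quotient of $D/I_D$, which proves \eqref{eq-cyclic}.

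By \eqref{eq-cyclic}, applied to $w=e_{J_{D'}}x_jv$, the right hand side of \eqref{eq-multiplicity} is bounded independently of $m$ and $v$. By the definition of $d$ we can choose $M$ with $\mu(M)>0$. So $m$ is bounded, and $V^K$ is finite dimensional.

Now let $R$ be arbitrary, and let $R'\supset R$ be uncountable and algebraically closed. The representation $V$ embeds into an irreducible quotient of $V\otimes_RR'$, and this quotient is admissible. Hence the image $B$ of $e_L\cH e_L$ in $\End_R(V^L)$ is a primitive algebra that satisfies a polynomial identity. By Kaplansky's theorem, its center $E$ is a field and $\dim_EB$ is finite. We embed $B$ into a matrix algebra over $E$ by its regular representation.

By Lemma \ref{Lemma-key}, $e_KBe_K$ lies in a finitely generated $R$-subalgebra of $B$, namely the one generated by the images of $e_LXe_L$ and of the $D\in\sD(K)$. So all matrix entries of elements of $e_KBe_K$ lie in one finitely generated $R$-subalgebra of $E$. As $e_KBe_K$ contains $Ee_K\neq0$, that subalgebra is $E$. The Nullstellensatz gives $E=R$. Hence $V^L$ is finite dimensional, and so is $V^K$.
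\end{proof}

We also need the bound on commuting matrices that is used in \cite{Ber74} and is usually attributed to Kazhdan. We include a proof that works over $R$. Put $\theta=1-2^{-r}$.

\begin{Lemma}\label{Lemma-matrices}
A unital algebra $D$ generated by at most $r$ commuting operators on an $n$-dimensional $R$-vector space $U$ has dimension at most $4n^{2\theta}$.
\end{Lemma}

\begin{proof}
Since $2\theta\geq1$, we may decompose $U$ into generalized eigenspaces and assume that the generators $t_1,\dots,t_k$ are nilpotent and that $n\geq1$. We show $\dim D\leq4n^{2-2^{1-k}}$ by induction on $k$. The case $k=0$ is clear.

Let $\mathfrak m$ be the ideal generated by the $t_i$, let $\gamma$ be the dimension of the unital algebra generated by $t_2,\dots,t_k$, and put $u=\lceil n/\sqrt\gamma\rceil$. For some $0\leq j<u$ we have $\dim\mathfrak m^jU/\mathfrak m^{j+1}U\leq n/u$. Then the $D$-module $\mathfrak m^jU$ has at most $n/u$ generators, so the image of $D\to\End(\mathfrak m^jU)$ has dimension at most $n^2/u\leq n\sqrt\gamma$. The kernel is annihilated by $t_1^j$, so its dimension is at most $\dim D/t_1^jD\leq j\gamma\leq n\sqrt\gamma$. Thus $\dim D\leq2n\sqrt\gamma$, and the induction hypothesis for $\gamma$ finishes the proof.
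\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-main}]
It suffices to bound $\dim V^{K_0}$ for a good subgroup $K_0$. For $i=0,1$, let $K_{i+1}$ be the intersection of $K_i$ and the groups $J_D$ for $D\in\sD(K_i)$. By Lemma \ref{Lemma-key} there are finite-dimensional subspaces $X,X'\subset\cH$ with
$$e_{K_1}\cH e_{K_1}\subset\sum_{D\in\sD(K_1)}XDX\qquad\text{and}\qquad e_{K_2}\cH e_{K_0}\subset\sum_{D\in\sD(K_0)}X'DX'.$$
Let $V$ be irreducible and smooth with $V^{K_0}\neq0$. The numbers $n_i=\dim V^{K_i}$ are finite by Lemma \ref{Lemma-admissible}.

By Burnside's theorem, $e_{K_1}\cH e_{K_1}$ surjects onto $\End_R(V^{K_1})$. The action of $D\in\sD(K_1)$ on $V$ is determined by its action on $V^{J_D}\subset V^{K_2}$. Hence the first inclusion and Lemma \ref{Lemma-matrices} give
$$n_1^2\leq4\,|\sD(K_1)|\,(\dim X)^2\,n_2^{2\theta}.$$
On the other hand, $V$ is generated by $V^{K_0}$, and $DV\subset V^{K_1}$ for $D\in\sD(K_0)$. Hence the second inclusion gives $V^{K_2}\subset X'V^{K_1}$, so that
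$$n_2\leq(\dim X')\,n_1.$$
Together these inequalities yield $n_1^{2-2\theta}\leq4\,|\sD(K_1)|\,(\dim X)^2(\dim X')^{2\theta}$. Since $\theta<1$ and $n_0\leq n_1$, this bounds $n_0$ independently of $V$.
\end{proof}

\section{Proof of Theorem \ref{Thm-building}}\label{Sec-building}

In this section $R=\bC$. The following lemma is presumably well known.

\begin{Lemma}\label{Lemma-unimodular}
If $G$ is $\sigma$-compact and uniformly admissible, then $G$ is unimodular.
\end{Lemma}

\begin{proof}
Let $K$ be a compact open subgroup, and let $\mathcal M$ be the corner cut out by $e_K$ in the group von Neumann algebra. By the proof of Corollary \ref{Cor-typeI}, $\mathcal M$ satisfies a standard identity. So it is a finite direct sum of matrix algebras over abelian von Neumann algebras.

Let $\Delta$ be the modular function of $G$. The Plancherel weight restricts to a faithful normal positive functional on $\mathcal M$, whose modular group multiplies $x=e_Kge_K$ by $\Delta(g)^{it}$. This modular group is conjugation by $h^{it}$, where $h$ is the density of the functional with respect to a trace (\cite[Chapters VII and VIII]{Tak03}). Thus $hxh^{-1}=\Delta(g)x$ in almost every matrix fiber. If $\Delta(g)\neq1$, then $x$ is nilpotent, because the fibers have bounded size. This is impossible for a probability measure.
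\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-building}]
One implication is Corollary \ref{Cor-geom}. Suppose conversely that $G$ is uniformly admissible. Let $\Ch$ be the set of chambers, $(W,S)$ the type of $\sB$, $l$ the length function and $\delta$ the Weyl distance. We refer to \cite{AB08} for their basic properties. The set $\Ch$ is countable, so $G$ is $\sigma$-compact.

Let $\mathcal E$ be the algebra, under matrix multiplication, of $G$-invariant functions on $\Ch\times\Ch$ that are supported on finitely many orbits. It acts faithfully on $\bC[\Ch]$ by $G$-endomorphisms. If a compact open subgroup $K$ fixes a chamber in each orbit, then $\bC[\Ch]$ is a direct summand of a finite power of $\cH e_K$. By the proof of Corollary \ref{Cor-typeI}, $\mathcal E$ therefore embeds into a product of matrix algebras of bounded size. In particular it satisfies a polynomial identity.

\emph{Step 1: $\sB$ is Euclidean.} Let $A_w\in\mathcal E$ be the characteristic function of the pairs at Weyl distance $w$. The $A_w$ are linearly independent, and $A_w=A_{s_1}\cdots A_{s_n}$ for a reduced expression $w=s_1\cdots s_n$. A finitely generated algebra with a polynomial identity has polynomial growth (\cite[Chapter 10]{KL00}), so $W$ has polynomial growth. An irreducible Coxeter group that is neither finite nor affine contains a non-abelian free group (\cite{dlH87}). Hence all irreducible components of $W$ are affine.

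\emph{Step 2: if $\lambda\in W$ is a non-trivial translation and $c\in\Ch$, then $G_c$ is transitive on $\{c'\mid\delta(c,c')=\lambda\}$.} Let $Q$ be the finite directed graph with vertex set $G\backslash\Ch$ whose arrows are the $G$-orbits of pairs $(c,c')$ with $\delta(c,c')=\lambda$. We must show that only one arrow leaves each vertex.

For $s\in S$, divide each row of $A_s$ by its sum. The result is symmetric, hence doubly stochastic. Multiplying these matrices along a reduced expression for $\lambda$ gives a doubly stochastic $P\in\mathcal E$ with the same support as $A_\lambda$. Give the arrow $G(c,c')$ the weight $P(c,c')/\vol(G_c\cap G_{c'})$, which is well defined by Lemma \ref{Lemma-unimodular}. The total weight leaving the vertex $Gc$ and the total weight entering it both equal $1/\vol(G_c)$. Consequently no arrow can enter a set of vertices that no arrow leaves. Applying this to the set of vertices reachable from the head of a given arrow, we see that every arrow lies on a closed path.

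We have $l(\lambda^n)=nl(\lambda)$. So $\delta(c,c')=\lambda^n$ if and only if there is a sequence $c=c_0,\dots,c_n=c'$ with all $\delta(c_{i-1},c_i)=\lambda$, and this sequence is then unique. Attach to a path in $Q$ the product in $\mathcal E$ of the characteristic functions of its arrows. It follows that distinct paths give non-zero functions with disjoint supports.

If two different arrows left the same vertex, we could extend them to closed paths, and after taking powers these paths would have the same length. The corresponding two elements of $\mathcal E$ would generate a free algebra. This contradicts the polynomial identity.

\emph{Step 3: the action is strongly transitive.} Let $1\neq w\in W$. Choose interior points $x$ of the base alcove and $y$ of its image under $w$ such that a positive integer multiple $\lambda$ of $y-x$ is a translation in $W$. Counting the walls crossed by the segment $[x,x+\lambda]$ gives $l(\lambda)=l(w)+l(w^{-1}\lambda)$. So there is a $G_c$-equivariant surjection from the chambers at distance $\lambda$ from $c$ onto those at distance $w$. By Step 2, $G_c$ is transitive on the latter.

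Given two adjacent chambers, the stabilizer of a third chamber of their common panel maps one to the other. Since $\sB$ is thick, $G$ is therefore transitive on chambers, and hence on the pairs of chambers at any given Weyl distance.

Finally, let $\Sigma$ and $\Sigma'$ be apartments containing a chamber $c$, and let $\iota:\Sigma\to\Sigma'$ be the type-preserving isomorphism that fixes $c$. Let $\lambda$ be a type-preserving translation of $\Sigma$ that is parallel to no wall. Choose $g_n\in G$ that agrees with $\iota$ on $\lambda^{-n}c$ and $\lambda^nc$. Then $g_n$ agrees with $\iota$ on all minimal galleries between these two chambers. Every chamber of $\Sigma$ lies on such a gallery for all large $n$. Thus $g_n\in G_c$ for large $n$, and any cluster point of $(g_n)$ in the compact group $G_c$ maps $\Sigma$ onto $\Sigma'$.
\end{proof}

\begin{thebibliography}{APVM13}
\small

\bibitem[AB08]{AB08} P. Abramenko and K. S. Brown, \emph{Buildings}, Graduate Texts in Mathematics 248, Springer, 2008.

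\bibitem[APVM13]{APVM13} P. Abramenko, J. Parkinson and H. Van Maldeghem, \emph{A classification of commutative parabolic Hecke algebras}, J. Algebra \textbf{385} (2013).

\bibitem[Ama03]{Ama03} O. Amann, \emph{Groups of tree-automorphisms and their unitary representations}, PhD thesis, ETH Z\"urich, 2003.

\bibitem[Ber72]{Ber72} I. N. Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. \textbf{6} (1972).

\bibitem[Ber74]{Ber74} I. N. Bernstein, \emph{All reductive $p$-adic groups are of type I}, Funct. Anal. Appl. \textbf{8} (1974), 91--93.

\bibitem[Blo05]{Blo05} C. Blondel, \emph{Quelques propri\'et\'es des paires couvrantes}, Math. Ann. \textbf{331} (2005), 243--257.

\bibitem[BK98]{BK98} C. J. Bushnell and P. C. Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. \textbf{77} (1998).

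\bibitem[CC15]{CC15} P.-E. Caprace and C. Ciobotaru, \emph{Gelfand pairs and strong transitivity for Euclidean buildings}, Ergodic Theory Dynam. Systems \textbf{35} (2015).

\bibitem[CKM23]{CKM23} P.-E. Caprace, M. Kalantar and N. Monod, \emph{A type I conjecture and boundary representations of hyperbolic groups}, Proc. London Math. Soc. \textbf{127} (2023).

\bibitem[CM15]{CM15} P.-E. Caprace and N. Monod, \emph{An indiscrete Bieberbach theorem: from amenable CAT(0) groups to Tits buildings}, J. \'Ec. polytech. Math. \textbf{2} (2015).

\bibitem[Cio15]{Cio15} C. Ciobotaru, \emph{A note on type I groups acting on $d$-regular trees}, arXiv:1506.02950.

\bibitem[Fin22]{Fin22} J. Fintzen, \emph{Supercuspidal representations in non-defining characteristics}, arXiv:2202.08859.

\bibitem[dlH87]{dlH87} P. de la Harpe, \emph{Groupes de Coxeter infinis non affines}, Exposition. Math. \textbf{5} (1987).

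\bibitem[HM26]{HM26} C. Houdayer and B. Morando, \emph{The type I conjecture for locally compact groups acting on trees}, arXiv:2611.34793.

\bibitem[HR19]{HR19} C. Houdayer and S. Raum, \emph{Locally compact groups acting on trees, the type I conjecture and non-amenable von Neumann algebras}, Comment. Math. Helv. \textbf{94} (2019).

\bibitem[KL00]{KL00} G. R. Krause and T. H. Lenagan, \emph{Growth of algebras and Gelfand--Kirillov dimension}, revised edition, Graduate Studies in Mathematics 22, AMS, 2000.

\bibitem[L\'ec10]{Lec10} J. L\'ecureux, \emph{Hyperbolic configurations of roots and Hecke algebras}, J. Algebra \textbf{323} (2010).

\bibitem[Neb99]{Neb99} C. Nebbia, \emph{Groups of isometries of a tree and the CCR property}, Rocky Mountain J. Math. \textbf{29} (1999).

\bibitem[Ols77]{Ols77} G. I. Ol'shanskii, \emph{Classification of the irreducible representations of the automorphism groups of Bruhat--Tits trees}, Funct. Anal. Appl. \textbf{11} (1977).

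\bibitem[Sem22]{Sem22} L. Semal, \emph{Radu groups acting on trees are CCR}, arXiv:2203.04189.

\bibitem[SW13]{SW13} Y. Shalom and G. A. Willis, \emph{Commensurated subgroups of arithmetic groups, totally disconnected groups and adelic rigidity}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem[Sol18]{Sol18} M. Solleveld, \emph{Pseudo-reductive and quasi-reductive groups over non-archimedean local fields}, J. Algebra \textbf{510} (2018).

\bibitem[Tak03]{Tak03} M. Takesaki, \emph{Theory of operator algebras II}, Springer, 2003.

\bibitem[Vig96]{Vig96} M.-F. Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\neq p$}, Progress in Mathematics 137, Birkh\"auser, 1996.

\bibitem[Wil94]{Wil94} G. A. Willis, \emph{The structure of totally disconnected, locally compact groups}, Math. Ann. \textbf{300} (1994).

\bibitem[Wil01]{Wil01} G. A. Willis, \emph{Further properties of the scale function on a totally disconnected group}, J. Algebra \textbf{237} (2001).

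\bibitem[Wil04]{Wil04} G. A. Willis, \emph{Tidy subgroups for commuting automorphisms of totally disconnected groups: an analogue of simultaneous triangularisation of matrices}, New York J. Math. \textbf{10} (2004).

\bibitem[Wil15]{Wil15} G. A. Willis, \emph{The nub of an automorphism of a totally disconnected, locally compact group}, Ergodic Theory Dynam. Systems \textbf{34}.

\end{thebibliography}

\end{document}
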